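\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\hilb}{\mathcal{H}}
\newcommand{\sps}{\mathfrak{h}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\dG}{\mathrm{d}\Gamma}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\kb}[2]{|#1\rangle\langle #2|}
\DeclareMathOperator{\Dom}{Dom}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
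\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\title[Controllability by a uniform electric field]{Controllability of Schr\"odinger equations by a uniform electric field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine in which traps a quantum particle can be steered by a spatially uniform, time-dependent force. For a confining, locally square integrable potential on $\R^d$, of polynomial growth if $d\geq2$, approximate controllability holds if and only if the potential is neither quadratic nor separable in Cartesian coordinates. In that case the propagators are strongly dense in the unitary group. No genericity or non-resonance assumption is made. The analytic tool is an averaging theorem obtained by integrating by parts twice in weak form.

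The method has two further applications. Interacting bosons or spinless fermions in a radial trap in dimension $d\geq2$ are controllable exactly when the trap is not harmonic, which is a converse to Kohn's theorem. For the hydrogen atom, and for every one-electron molecule with fixed nuclei, all unitary transformations of the bound states can be approximated.
\end{abstract}

\maketitle

\section{Introduction}

A uniform electric field is the simplest means of acting on a charged quantum particle, and it is the standard model of a laser pulse in the dipole approximation. In a potential $V$ the state obeys
\begin{equation}\label{eq:main}
 \ii\partial_t\psi=\bigl(-\Delta+V(x)+u(t)\cdot x\bigr)\psi,\qquad x\in\R^d,
\end{equation}
where the control $u$ is piecewise constant with values in $\R^d$. The equation is \emph{approximately controllable} if any unit vector can be brought arbitrarily close to any other by a suitable control in a suitable time. This fails for the harmonic oscillator \cite{MR} and holds for generic confining potentials \cite{MS}. For a given potential, however, the known criteria require information on resonances between eigenvalues and on matrix elements between eigenfunctions, and such information is rarely available. The aim of this article is to decide the question from $V$ alone.

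The starting point is easiest to see for bounded operators. Let $U(t)$ be the propagator of $H(t)$, let $A$ be a fixed Hamiltonian, and let $S(t)=\int_0^t[H(s)-A]\,\dd s$ be their \emph{relative action}. Integrating the Duhamel formula by parts gives \cite{BFGY}
\begin{equation}\label{eq:bounded}
 \|U(1)-\e^{-\ii A}\|\leq\|S(1)\|+\int_0^1\|S(t)\|\bigl(\|H(t)\|+\|A\|\bigr)\,\dd t .
\end{equation}
Thus a rapidly varying Hamiltonian acts like its mean. A strong uniform field can displace the particle relative to the trap in an arbitrarily short time. By \eqref{eq:bounded}, one expects that $V$ can then be replaced by any average of its translates, so that $d$ scalar controls produce a large family of effective potentials.

Two difficulties remain. The operators are unbounded, and they have no evident common invariant domain. Moreover, the translates of $V$ may span a very small space, as they do for $x^4$ or $x^2+\cos x$, and one has to find out what such a space generates.

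\subsection{Results}

For the first difficulty we use an idea of Balmaseda, Lonigro and P\'erez-Pardo \cite{BLP}, developed there for the rotating-wave approximation in spin--boson models. They carry out the integration by parts inside scalar products, and recover a norm estimate from an identity that is quadratic in the error. Their theorem requires bounds along both evolutions. Theorem~\ref{thm:averaging} is a version in which only the test vectors need to be regular.

The second difficulty is the main subject of the paper. Call $V$ \emph{quadratic} if it agrees almost everywhere with a polynomial of degree at most two. Call it \emph{separable} if $V(y+z)=V_1(y)+V_2(z)$ almost everywhere, where $y\in E$, $z\in E^\perp$ and $E$ is a proper nonzero subspace of $\R^d$. We prove the following.

\begin{enumerate}
\item For confining potentials as in Hypothesis~\ref{hyp:trap}, Eq.~\eqref{eq:main} is approximately controllable if and only if $V$ is neither quadratic nor separable (Theorem~\ref{thm:one}). On the line, the harmonic oscillator is therefore the only exception. If $V$ grows at least linearly, arbitrarily weak fields suffice.
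\item A single uniform field controls the full state of $N$ interacting bosons or spinless fermions, under an explicit anharmonicity condition on the trap (Theorem~\ref{thm:many}). For radial traps in dimension $d\geq2$ we obtain a necessary and sufficient condition (Corollary~\ref{cor:radial}). The Coulomb repulsion in $\R^3$ is allowed.
\item For $V(x)=-\sum_kZ_k|x-R_k|^{-1}$ in $\R^3$, every unitary operator on the closed span of the bound states is a strong limit of propagators (Theorem~\ref{thm:coulomb}). Here the spectrum has a continuous part and, for hydrogen, is highly degenerate.
\end{enumerate}

\subsection{Context and related work}

Exact controllability of bilinear systems is obstructed in the natural state spaces \cite{BMS}, which motivates the approximate notion. Equation~\eqref{eq:main} also describes a particle in a moving well. For the infinite square well, exact results in smoother spaces were obtained in \cite{BC}.

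For discrete spectrum, sufficient conditions for approximate controllability were given in \cite{CMSB,Ner,BCCS}. They combine non-resonance of spectral gaps with connectedness of the coupling matrix, and they hold generically \cite{MS}. The Lie--Galerkin condition of \cite{BCS} admits degeneracies, but it must still be checked on the eigenfunctions of each model. For decaying potentials, approximate stabilization of bound states was proved in \cite{Mir} under non-degeneracy and dispersive assumptions. In small time, controllability of \eqref{eq:main} fails for smooth potentials of at most quadratic type \cite{BCT}. It can be restored by adding a control with a Gaussian profile \cite{BP}.

For several particles, the obstruction in harmonic traps is the decoupling of the centre of mass \cite{Kohn,Dobson}. The expectation that one nonlinearity makes an oscillator universal goes back at least to \cite{LB}, where all quadratic Hamiltonians are available as controls and the argument is formal. To our knowledge, no necessary and sufficient condition on $V$ was known for \eqref{eq:main}, and results (2) and (3) are also new.

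Several ingredients are borrowed. Averaging a potential over its translates is the Kramers--Henneberger method \cite{Hen}. The limit that produces $|\nabla f|^2$ from $f$ is due to Duca and Nersesyan \cite{DN}, and fast translations appear in \cite{DP,BP}. Recurrence and Lie algebras of bounded generators are used for pure point spectrum in \cite{Keyl}, and resonant averaging is used for control in \cite{Cha}. The last step for $N$ particles rests on a finite-dimensional theorem of Oszmaniec and Zimbor\'as \cite{OZ}. The new steps are the classification in Sections~\ref{sec:generated} and~\ref{sec:one}, and the reduction to rank-one generators in Section~\ref{sec:coulomb}.

\subsection{Outline}

Section~\ref{sec:general} proves the averaging theorem and derives from it the closure properties of the set of attainable Hamiltonians. Section~\ref{sec:application} introduces the model, describes the potentials that the field generates, and proves the three controllability theorems. Section~\ref{sec:discussion} discusses their limitations.

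\section{Averaging without invariant domains: definitions and main results}\label{sec:general}

Hilbert spaces are complex and separable, and scalar products are antilinear in the first argument. The unitary group $\cU(\hilb)$ carries the strong topology.

\begin{hypothesis}\label{hyp:abstract}
$\cK$ is a closed subspace of $\hilb$, and $A$ is a self-adjoint operator on $\cK$ with core $\cC$. For each $n$, $\{H_n(t)\}_{t\in[0,1]}$ is a family of self-adjoint operators on $\hilb$ whose domains contain $\cC$. Each family is either piecewise constant, or bounded and strongly continuous. Its propagator from time $0$ is $U_n(t)$.
\end{hypothesis}

\begin{definition}
A \emph{corrector} for $H_n$ is a continuous, piecewise $C^1$ map $\chi:[0,1]\to\hilb$ such that $\chi(0)=0$, $\chi(t)\in\Dom H_n(t)$, and $H_n(t)\chi(t)$ is piecewise continuous. For $\Phi\in\cC$ set
\begin{equation}
 \delta_n(\Phi):=\inf_\chi\Bigl\{\sup_t\|\chi(t)\|+\int_0^1\bigl(\|H_n\chi\|+\|(H_n-A)\Phi-\dot\chi\|\bigr)\,\dd t\Bigr\}.
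\end{equation}
\end{definition}

The natural corrector is the relative action applied to $\Phi$, for which the last term vanishes. The definition allows it to be replaced by a more regular vector.

\begin{theorem}\label{thm:averaging}
Assume Hypothesis~\ref{hyp:abstract}. If $\delta_n(\Phi)\to0$ for every $\Phi\in\cC$, then $U_n(1)\Psi\to\e^{-\ii A}\Psi$ for every $\Psi\in\cK$.
\end{theorem}

\begin{proof}
It suffices to take a unit vector $\Psi\in\Dom A^2$. Put $\psi_n(t)=U_n(t)\Psi$ and, for $\Phi\in\Dom A$,
\begin{equation}
 r_{n,t}(\Phi):=\ip{\Phi}{\psi_n(t)}-\ip{\Phi}{\Psi}+\ii\int_0^t\ip{A\Phi}{\psi_n(s)}\,\dd s .
\end{equation}
Then $|r_{n,t}(\Phi)|\leq2\|\Phi\|+\|A\Phi\|$. For $\Phi\in\cC$, the weak Schr\"odinger equation gives
\[
 r_{n,t}(\Phi)=-\ii\int_0^t\ip{(H_n-A)\Phi}{\psi_n}\,\dd s .
\]
For any corrector, a further integration by parts gives
\[
 \int_0^t\ip{\dot\chi}{\psi_n}\,\dd s=\ip{\chi(t)}{\psi_n(t)}+\ii\int_0^t\ip{H_n\chi}{\psi_n}\,\dd s .
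\]
Hence $|r_{n,t}(\Phi)|\leq\delta_n(\Phi)$. Since $\cC$ is a core, $\sup_t|r_{n,t}(\Phi)|\to0$ for all $\Phi\in\Dom A$.

The path $\phi(t)=\e^{-\ii tA}\Psi$ is $C^1$ in the graph norm of $A$. By the definition of $r_{n,t}$, the function $\ip{\phi(t)}{\psi_n(t)}-r_{n,t}(\phi(t))$ equals $1$ at $t=0$ and has derivative $-r_{n,t}(\dot\phi(t))$. Therefore
\begin{align}
 \tfrac12\|\psi_n(1)-\phi(1)\|^2&=1-\operatorname{Re}\ip{\phi(1)}{\psi_n(1)}\nonumber\\
 &\leq|r_{n,1}(\phi(1))|+\int_0^1|r_{n,t}(\dot\phi(t))|\,\dd t ,
\end{align}
which tends to zero by dominated convergence.
\end{proof}

\begin{corollary}\label{cor:rules}
Let $A,\cK,\cC$ be as above, and let $A_1,A_2,\dots$ be self-adjoint operators on $\hilb$ whose domains contain $\cC$. The following limits hold strongly on $\cK$, for every $t\in\R$.
\begin{itemize}
\item[(i)] If $A_n\Phi\to A\Phi$ for all $\Phi\in\cC$, then $\e^{-\ii tA_n}\to\e^{-\ii tA}$.
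\item[(ii)] If $\bigcap_{k\leq m}\Dom A_k$ is dense in $\hilb$ and $A=\frac1m\sum_{k\leq m}A_k$ on $\cC$, then
\[
 \bigl(\e^{-\ii tA_m/(mn)}\cdots\e^{-\ii tA_1/(mn)}\bigr)^n\to\e^{-\ii tA}.
\]
\end{itemize}
\end{corollary}

\begin{proof}
By rescaling, take $t=1$. For (i) use $\chi=0$. For (ii), let $H_n$ run $n$ times through $A_1,\dots,A_m$, spending equal time on each. Fix $\Phi\in\cC$ and $\varepsilon>0$. The vectors $(A_k-A)\Phi$ sum to zero, so there are $\zeta_k\in\bigcap_j\Dom A_j$ with $\sum_k\zeta_k=0$ and $\|\zeta_k-(A_k-A)\Phi\|<\varepsilon$. Let $\dot\chi=\zeta_k$ while $H_n=A_k$. Then $\chi$ and $H_n\chi$ are $O(1/n)$, so $\limsup_n\delta_n(\Phi)\leq\varepsilon$.
\end{proof}

\begin{remark}
For $\cK=\hilb$, the corollary consists of the classical approximation and product theorems of Trotter and Kato. Approximate correctors are close to the perturbed test functions of Kurtz \cite{Kurtz}. We shall also need proper subspaces $\cK$, and the time-dependent case of Theorem~\ref{thm:averaging}.
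\end{remark}

\begin{definition}\label{def:g}
Let $\cG\subset\cU(\hilb)$ be a closed semigroup containing the identity. Let $\fg_+$ be the set of self-adjoint $A$ with $\e^{-\ii tA}\in\cG$ for all $t\geq0$, and let $\fg:=\fg_+\cap(-\fg_+)$. Let $\fb$ be the complex span of the bounded elements of $\fg$.

For a closed subspace $\cK$, let $\cG_\cK$ be the set of unitaries on $\cK$ that are strong limits, on $\cK$, of sequences in $\cG$. It is a closed semigroup in $\cU(\cK)$.
\end{definition}

\begin{lemma}\label{lem:closure}
\begin{itemize}
\item[(i)] Let $A$ be self-adjoint on $\hilb$ with core $\cC$. Suppose that, on $\cC$, $A$ is a finite sum or a pointwise sequential limit of elements of $\fg_+$. Then $A\in\fg_+$. The same holds for $\fg$.
\item[(ii)] If $A$ has an orthonormal basis of eigenvectors, then $\e^{-\ii t_nA}\to1$ for some $t_n\to\infty$. If also $A\in\fg_+$, then $A\in\fg$.
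\item[(iii)] The space $\fb$ is closed under adjoints, commutators and strong limits of sequences. Its self-adjoint elements belong to $\fg$. If $\fb=\mathcal B(\hilb)$, then $\cG=\cU(\hilb)$.
\item[(iv)] If $G,G^{-1}\in\cG$, then conjugation by $G$ preserves $\fg_+$, $\fg$ and $\fb$.
\end{itemize}
\end{lemma}

\begin{proof}
Item (i) follows from Corollary~\ref{cor:rules}, and (iv) is immediate. In (ii), the sequence exists by Dirichlet's theorem on simultaneous approximation, and then $\e^{\ii sA}=\lim_n\e^{-\ii(t_n-s)A}$.

By (i), the bounded elements of $\fg$ form a real vector space that is closed under strong limits of sequences. By convexity it is also closed under weak limits of sequences. Applying this to real and imaginary parts shows that $\fb$ is closed under strong limits of sequences. For bounded $A,B\in\fg$, the operator $\ii[A,B]$ is the norm limit of $t^{-1}(\e^{\ii tA}B\e^{-\ii tA}-B)$, so it lies in $\fg$. Finally, every unitary is $\e^{-\ii B}$ for a bounded self-adjoint $B$.
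\end{proof}

\section{Application: control by a uniform field}\label{sec:application}

\subsection{The model}\label{sec:model}

Let $\sps=L^2(\R^d)$ and $N\geq1$. Let $\hilb$ be either the symmetric or the antisymmetric subspace of $\sps^{\otimes N}$. For an operator $b$ on $\sps$, write $b^{(j)}$ for its action on the $j$th particle, $\dG(b)=\sum_jb^{(j)}$ and $\Gamma(b)=b^{\otimes N}$. We put $f_a=f(\cdot+a)$, $\tau_af=f_a$, $p=-\ii\nabla$ and $\partial_\xi=\xi\cdot\nabla$. The controlled equation is
\begin{equation}\label{eq:many}
 \ii\partial_t\psi=\bigl(H+\dG(u(t)\cdot x)\bigr)\psi,\qquad H=\dG(-\Delta+V)+\sum_{j<k}w(x_j-x_k).
\end{equation}
For $N=1$ this is \eqref{eq:main}. Until Section~\ref{sec:coulomb} we assume the following.

\begin{hypothesis}\label{hyp:trap}
The functions $V,w\in L^2_{\rm loc}(\R^d)$ are real and bounded below, $w$ is even, and $V(x)\to\infty$ as $|x|\to\infty$. If $d\geq2$, then $V$ is \emph{tempered}, meaning that $\int_{|x|<R}|V|$ grows at most polynomially in $R$.
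\end{hypothesis}

Let $\cC=\hilb\cap C_c^\infty(\R^{dN})$. For each constant $u$, the operator $H+\dG(u\cdot x)$ is essentially self-adjoint on $\cC$ by the Faris--Lavine theorem \cite[Thm.~X.38 and its corollary]{RS}. The same is true on $C_c^\infty(\R^{dN})$ in $\sps^{\otimes N}$. Multiplication by a real $L^2_{\rm loc}$ function is also essentially self-adjoint on these domains. We identify all these operators with their closures.

From now on, $\cG$ is the closure in $\cU(\hilb)$ of the set of all propagators of \eqref{eq:many}, over all times and all piecewise constant controls. The sets $\fg_+,\fg,\fb$ are those of Definition~\ref{def:g}. Since $H$ has compact resolvent, Lemma~\ref{lem:closure}(ii) gives $H\in\fg$.

\begin{lemma}\label{lem:kicks}
\begin{itemize}
\item[(i)] Let $t_n\in\R$ and $\kappa_n\in\R^{dN}$ satisfy $t_n\to0$ and $2t_n\kappa_n\to b$. Then, strongly on $\sps^{\otimes N}$,
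\begin{equation}\label{eq:boost}
 \e^{-\ii t_n|\kappa_n|^2}\,\e^{-\ii\kappa_n\cdot x}\,\e^{\ii t_nH}\,\e^{\ii\kappa_n\cdot x}\to\e^{\ii b\cdot p}.
\end{equation}
\item[(ii)] For all $k,a\in\R^d$ we have $\dG(k\cdot x)\in\fg$, $\Gamma(\tau_a)\in\cG$ and $H+\dG(V_a-V)\in\fg_+$.
\end{itemize}
\end{lemma}

\begin{proof}
The left-hand side of \eqref{eq:boost} is $\e^{\ii A_n}$, where $A_n=t_nH+2t_n\kappa_n\cdot p$ on test functions. Corollary~\ref{cor:rules}(i) gives (i).

On $\cC$ we have $n^{-1}(H+\dG(nk\cdot x))\to\dG(k\cdot x)$. As $k$ is arbitrary, $\dG(k\cdot x)\in\fg$. For $a\neq0$, apply (i) with $b=(a,\dots,a)$, $t_n=-|b|^2/(8\pi n)$ and $\kappa_n=b/(2t_n)$. The scalar factor in \eqref{eq:boost} equals $1$ and the other factors lie in $\cG$, so $\Gamma(\tau_a)\in\cG$. Conjugating $H$ by $\Gamma(\tau_a)$ gives the last claim.
\end{proof}

\subsection{The potentials generated by the field}\label{sec:generated}

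Define
\begin{align*}
 \cM&:=\{f\in L^2_{\rm loc}(\R^d):\ \dG(\operatorname{Re}f),\,\dG(\operatorname{Im}f)\in\fg\},\\
 \fl&:=\{b\in\mathcal B(\sps):\ \dG(b)\in\fb\},\\
 \Xi&:=\{\xi\in\R^d:\ \e^{\ii\xi\cdot x}\in\cM\}.
\end{align*}
By Lemma~\ref{lem:closure}, $\fl$ is a complex Lie algebra, closed under adjoints and under strong limits of sequences. It is invariant under conjugation by $\e^{\ii f}$ for real $f\in\cM$. A bounded function belongs to $\fl$ if and only if it belongs to $\cM$.

\begin{lemma}\label{lem:M}
The set $\cM$ is a closed subspace of $L^2_{\rm loc}$, invariant under translations and complex conjugation. It contains the affine functions and all differences $V_a-V$. If $f,g\in\cM$ are smooth, then $\nabla f\cdot\nabla g\in\cM$.
\end{lemma}

\begin{proof}
The first statement follows from Lemmas~\ref{lem:closure} and~\ref{lem:kicks}, which also show that $\cM$ contains the linear functions. Both $H$ and its conjugate $H+\dG(V_a-V)$ lie in $\fg$, hence so does their difference. For smooth real $f\in\cM$,
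\[
 n^{-2}\,\e^{-\ii n\dG(f)}\,H\,\e^{\ii n\dG(f)}\to\dG(|\nabla f|^2)\quad\text{on }\cC .
\]
Thus $|\nabla f|^2\in\cM$, and polarization gives the last statement. A linear $f$ yields the constants.
\end{proof}

In particular, $\cM$ is invariant under convolution with test functions, so its smooth elements are dense in it. The next lemma produces a first nontrivial bounded generator.

\begin{lemma}\label{lem:frequency}
If $V$ is not quadratic, then $\Xi\neq\{0\}$.
\end{lemma}

\begin{proof}
By the Hahn--Banach theorem, a function belongs to $\cM$ if it is annihilated by every compactly supported $\varrho\in L^2$ that annihilates $\cM$. Below, $\varrho$ denotes any such function.

\emph{Step 1: it suffices to find a tempered $f\in\cM$ that is not a polynomial.} We have $\int\varrho(x)f(x+a)\,\dd x=0$ for all $a$. Taking Fourier transforms gives $\hat\varrho(-\xi)\hat f(\xi)=0$. Hence $\int\varrho(x)\e^{\ii\xi\cdot x}\,\dd x=0$ for $\xi\in\operatorname{supp}\hat f$, and so $\operatorname{supp}\hat f\subset\Xi$. This support is not contained in $\{0\}$.

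\emph{Step 2: it suffices to find a real polynomial $f\in\cM$ of degree $m\geq3$.} The polynomial $g=|\nabla f|^2\in\cM$ is nonnegative and has degree $2m-2$. Let $\varphi_t$ be the flow of the vector field $Y=-\nabla g\cdot\nabla$. Along it, $\int_0^t|\dot\varphi_s(x)|^2\,\dd s\leq g(x)$. So the flow exists for all $t\geq0$, and
\begin{equation}\label{eq:flow}
 |\varphi_t(x)|\leq|x|+\sqrt{t\,g(x)}\leq C_t(1+|x|)^{m-1}.
\end{equation}
The flow is jointly real-analytic in $(t,x)$. Therefore $t\mapsto\int\varrho\,\varphi_t$ is real-analytic near each point of $[0,\infty)$. Its derivatives at $t=0$ have components $\int\varrho\,Y^nx_k$. These vanish, because $Y^nx_k\in\cM$ by Lemma~\ref{lem:M}. Thus the components of $\varphi_t$ belong to $\cM$ for all $t\geq0$.

If these components were all polynomials, their degrees would be at most $m-1$ by \eqref{eq:flow}. The same would hold for $-\nabla g=\lim_{t\downarrow0}(\varphi_t-x)/t$, whose degree is $2m-3>m-1$. So one of them is not a polynomial, and Step~1 applies.

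\emph{Step 3: tempered $V$.} Suppose first that $V$ is not a polynomial. Then $\hat V$ is not supported at the origin, and neither is $(\e^{\ii a\cdot\xi}-1)\hat V$ for a suitable $a$. Step~1 applies to $V_a-V$. If $V$ is a polynomial, it has degree at least four, since it is bounded below and not quadratic. Step~2 then applies to a suitable $V_a-V$.

\emph{Step 4: arbitrary growth for $d=1$.} By Schwartz's theorem \cite{Schwartz}, a closed translation-invariant subspace of $C^\infty(\R)$ is the closed span of the functions $x^j\e^{\lambda x}$ that it contains. Apply this to $\cM\cap C^\infty$, which is closed under differentiation. If some $\lambda\neq0$ occurs, then $\e^{\lambda x}\in\cM$. If $\lambda$ is imaginary we are done. Otherwise Lemma~\ref{lem:M} gives $\e^{ncx}\in\cM$ for $c=2\operatorname{Re}\lambda$ and all $n\geq0$, and the Weierstrass theorem gives $\Xi=\R$. If only $\lambda=0$ occurs, either Step~2 applies or all elements of $\cM$ are quadratic. In the latter case $V$ has degree at most three, so it is quadratic, being bounded below.
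\end{proof}

The kinetic energy converts a plane wave into translations. The point of the next lemma is that translations become available as \emph{generators}, and not only as elements of $\cG$.

\begin{lemma}\label{lem:translations}
If $\xi\in\Xi\setminus\{0\}$, then $\tau_a\in\fl$ for every $a\in\R\xi$.
\end{lemma}

\begin{proof}
Since $\nabla\e^{\ii n\xi\cdot x}\cdot\nabla\e^{\ii\xi\cdot x}=-n|\xi|^2\e^{\ii(n+1)\xi\cdot x}$, we have $k_n:=n\xi\in\Xi$ for all $n\geq1$. Choose real $t_n$ such that $2t_nk_n\to a$ and $t_n|k_n|^2\in\frac\pi2+2\pi\Z$. This is possible because the admissible values of $2t_n|k_n|$ have spacing $4\pi/|k_n|$. The operators
\[
 C_n:=\bigl[\dG(\e^{-\ii k_n\cdot x}),\ \e^{\ii t_nH}\dG(\e^{\ii k_n\cdot x})\e^{-\ii t_nH}\bigr]
\]
belong to $\fb$. We compute their limit on $\sps^{\otimes N}$.

Let $\kappa^j\in\R^{dN}$ have $k_n$ in the $j$th slot and zero elsewhere, and put $\Omega(\kappa)=\e^{-\ii\kappa\cdot x}\e^{\ii t_nH}\e^{\ii\kappa\cdot x}$. Then
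\[
 C_n=\sum_{j,l}\e^{\ii(\kappa^j-\kappa^l)\cdot x}\Bigl\{\Omega(\kappa^j)\Omega(0)^*-\Omega(\kappa^j-\kappa^l)\Omega(-\kappa^l)^*\Bigr\}.
\]
By \eqref{eq:boost}, we have the strong limits
\[
 \Omega(0)\to1,\qquad\Omega(\pm\kappa^j)\to\ii\tau_{\pm a}^{(j)},\qquad\Omega(\kappa^j-\kappa^l)\to-\tau_a^{(j)}\tau_{-a}^{(l)}\quad(j\neq l).
\]
The limits are unitary, so the adjoints converge too. The expression in braces tends to $0$ for $j\neq l$ and to $2\ii\tau_a^{(j)}$ for $j=l$. Hence $C_n\to2\ii\,\dG(\tau_a)$ strongly.
\end{proof}

For a closed subgroup $\Lambda\subset\R^d$, let $\Lambda^*=\{\zeta:\zeta\cdot\lambda\in2\pi\Z\text{ for all }\lambda\in\Lambda\}$. Recall that $\Lambda^{**}=\Lambda$. A distribution is $\Lambda$-periodic if it is invariant under all translations in $\Lambda$.

\begin{proposition}\label{prop:structure}
Suppose that $V$ is not quadratic. There is a closed subgroup $\Lambda\subset\R^d$, with $E:=\operatorname{span}\Lambda^*\neq\{0\}$ and $E^\perp\subset\Lambda$, such that:
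\begin{itemize}
\item[(i)] $\Lambda^*\subset\Xi$;
\item[(ii)] $\partial_\eta f$ is $\Lambda$-periodic for all $f\in\cM$ and $\eta\in E$;
\item[(iii)] if $\Lambda=\{0\}$, then $\fl=\mathcal B(\sps)$.
\end{itemize}
\end{proposition}

\begin{proof}
For $\xi\in\Xi\setminus\{0\}$, let $\Lambda_\xi$ be the closed group of common periods of the distributions $\partial_\xi f$, $f\in\cM$. Taking $f=\e^{\ii\xi\cdot x}$ shows that $\xi\in\Lambda_\xi^*$. For smooth real $f\in\cM$, Lemma~\ref{lem:translations} gives
\begin{equation}\label{eq:key}
 \fl\ni\e^{-\ii nf}\,\tau_{\xi/n}\,\e^{\ii nf}=\e^{\ii n(f_{\xi/n}-f)}\,\tau_{\xi/n}\longrightarrow\e^{\ii\partial_\xi f}\quad\text{strongly}.
\end{equation}
Hence $\e^{\ii\partial_\xi f}\in\cM$. Since $\cM$ is a vector space, these functions form a multiplicative group. Their span is therefore a unital self-adjoint algebra of continuous functions on $\R^d/\Lambda_\xi$.

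This algebra separates points. Indeed, if it does not separate $x$ and $y$, then $\partial_\xi f(x)=\partial_\xi f(y)$ for all smooth $f\in\cM$. Translation invariance and mollification then give $x-y\in\Lambda_\xi$. By the Stone--Weierstrass theorem on compact sets, $\cM$ contains all continuous $\Lambda_\xi$-periodic functions. In particular $\Lambda_\xi^*\subset\Xi$.

Now let $\eta\in\Lambda_\xi^*\setminus\{0\}$. We claim that $\Lambda_\eta=\Lambda_\xi$. If $\zeta\in\Lambda_\xi^*$ and $\zeta\cdot\eta\neq0$, then $\partial_\eta\e^{\ii\zeta\cdot x}$ is a nonzero multiple of $\e^{\ii\zeta\cdot x}$, so $\zeta\in\Lambda_\eta^*$. If $\zeta\cdot\eta=0$, the same conclusion follows from $\zeta=(\zeta+\eta)-\eta$. Thus $\Lambda_\xi^*\subset\Lambda_\eta^*$. In particular $\xi\in\Lambda_\eta^*$, and exchanging $\xi$ and $\eta$ proves the claim.

Take $\Lambda=\Lambda_\xi$, with $\xi$ given by Lemma~\ref{lem:frequency}. Then (i) holds, and (ii) follows from the claim by linearity in $\eta$. Also $E^\perp\subset\Lambda^{**}=\Lambda$.

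If $\Lambda=\{0\}$, then $\fl$ contains every $\e^{\ii\zeta\cdot x}$ and, by Lemma~\ref{lem:translations}, every $\tau_a$. The identity
\begin{equation}\label{eq:weyl}
 [\e^{\ii\zeta\cdot x},\tau_a]=(1-\e^{\ii\zeta\cdot a})\,\e^{\ii\zeta\cdot x}\tau_a
\end{equation}
and strong continuity show that $\fl$ contains all Weyl operators $\e^{\ii\zeta\cdot x}\tau_a$. Their span is an irreducible unital $*$-algebra. The density theorems of von Neumann and Kaplansky give (iii).
\end{proof}

\subsection{One particle in a trap}\label{sec:one}

Here $N=1$, so that $\fl=\fb$. Proposition~\ref{prop:structure}(ii) applies to the differences $V_a-V$, which do not detect the quadratic part of $V$. One more commutator recovers it.

\begin{lemma}\label{lem:gradient}
Let $N=1$, and let $\Lambda,E$ be as in Proposition~\ref{prop:structure}. Then $\partial_\eta V$ is $\Lambda$-periodic for all $\eta\in E$.
\end{lemma}

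\begin{proof}
It suffices to take $\eta\in\Lambda^*\setminus\{0\}$. Let $a=s\eta$, with $s>0$ so small that $c:=\e^{\ii\eta\cdot a}\neq1$. Put $g=\e^{\ii\eta\cdot x}$ and $D=V_a-V\in\cM$. By Lemma~\ref{lem:translations} and \eqref{eq:weyl}, both $\tau_a$ and $g\tau_{-a}$ belong to $\fb$. Hence so does
\[
 Z_t:=\Bigl[g\tau_{-a},\ \frac{\e^{\ii tH}\tau_a\e^{-\ii tH}-\tau_a}{\ii t}\Bigr].
\]
Weyl operators preserve $\cC\subset\Dom H$, and $[H,\tau_a]=-D\tau_a$ on $\cC$. Therefore, as $t\to0$,
\[
 Z_t\Phi\to h\Phi,\qquad Z_t^*\Phi\to\bar h\Phi\qquad(\Phi\in\cC),
\]
where
\[
 h=g\,(cD-D_{-a})=(c-1)\,gD+g\,(D-D_{-a}).
\]
Lemma~\ref{lem:closure}(i), applied to real and imaginary parts, gives $h\in\cM$.

By Proposition~\ref{prop:structure}(ii), $\partial_\eta h$ and $\partial_\eta D$ are $\Lambda$-periodic. So are $g$ and $D-D_{-a}=\int_0^s(\partial_\eta D)_{-r\eta}\,\dd r$. It follows that $\partial_\eta(gD)=\ii|\eta|^2gD+g\,\partial_\eta D$ is $\Lambda$-periodic, and hence that $D$ is. Finally, $D/s\to\partial_\eta V$ in distributions as $s\to0$.
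\end{proof}

\begin{theorem}\label{thm:one}
Let $V$ satisfy Hypothesis~\ref{hyp:trap}. The following are equivalent:
\begin{itemize}
\item[(a)] Eq.~\eqref{eq:main} is approximately controllable;
\item[(b)] the propagators of \eqref{eq:main} are strongly dense in $\cU(L^2(\R^d))$;
\item[(c)] $V$ is neither quadratic nor separable.
\end{itemize}
If $V(x)\geq c|x|-C$ for some $c>0$, the equivalence remains true with controls restricted to $|u(t)|\leq\delta$, for any $\delta>0$.
\end{theorem}

\begin{proof}
Clearly (b) implies (a). If $V$ is separable, every propagator is a tensor product on $L^2(E)\otimes L^2(E^\perp)$. It then preserves the set of product vectors, which is closed and proper. If $V$ is quadratic, the ground state evolves into coherent states, whose moduli are translates of one Gaussian \cite{MR}. So (a) implies (c).

Assume (c), and take $\Lambda,E$ from Proposition~\ref{prop:structure}. Since $E^\perp\subset\Lambda$, Lemma~\ref{lem:gradient} gives $\partial_\nu\partial_\eta V=0$ for $\eta\in E$ and $\nu\in E^\perp$. As $V$ is not separable, $E=\R^d$. Thus $\nabla V$ is $\Lambda$-periodic, and $V_\lambda-V$ is constant for every $\lambda\in\Lambda$. The constant is zero because $V$ is bounded below. Since $V\to\infty$, this forces $\lambda=0$. Hence $\fb=\mathcal B(\sps)$, and Lemma~\ref{lem:closure}(iii) gives (b).

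For the last statement, let $\cG^\delta$ and $\fg^\delta$ be defined using the restricted controls. For small $|u|$, the operator $H+u\cdot x$ has compact resolvent and so lies in $\fg^\delta$. Taking differences, multiples and sums by Lemma~\ref{lem:closure}(i), we obtain $H+u\cdot x\in\fg^\delta$ for every $u$. Hence $\cG^\delta=\cG$.
\end{proof}

\begin{example}
On the line, the potentials $x^4$, $(x^2-1)^2$, $|x|$, $\cosh x$ and $x^2+\cos x$ are all controllable by arbitrarily weak fields. In the plane, $y^4+yz+z^2$ is controllable, while $y^4+z^2$ is not.
\end{example}

\subsection{Interacting particles}\label{sec:many}

Let $N\geq2$. We use a slightly stronger form of condition (c).

\begin{hypothesis}\label{hyp:anharmonic}
There is no quadratic polynomial $q$ for which $V-q$ is separable. Moreover, the distributional Hessian of $V$ has no nonzero period.
\end{hypothesis}

This holds, for instance, for a harmonic trap with any nonzero compactly supported perturbation.

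\begin{lemma}\label{lem:onebody}
Under Hypotheses~\ref{hyp:trap} and~\ref{hyp:anharmonic}, $\Gamma(U)\in\cG$ for every $U\in\cU(\sps)$.
\end{lemma}

\begin{proof}
The potential is not quadratic, so Proposition~\ref{prop:structure} applies. Use its item (ii) for $V_a-V$ and differentiate in $a$. This shows that $\nabla\partial_\eta V$ is $\Lambda$-periodic for $\eta\in E$. Hence $\partial_\nu\partial_\eta V$ is constant for $\eta\in E$ and $\nu\in E^\perp$. If $E^\perp\neq\{0\}$, then $V$ differs from a separable function by a bilinear form, which is excluded. So $E=\R^d$, the Hessian is $\Lambda$-periodic, and $\Lambda=\{0\}$. Thus $\fl=\mathcal B(\sps)$, and we conclude from $\Gamma(\e^{-\ii b})=\e^{-\ii\dG(b)}$.
\end{proof}

For a finite-dimensional subspace $F\subset\sps$, put $\cK_F=\hilb\cap F^{\otimes N}$. We shall use the following consequence of \cite[Thms.~1 and~2]{OZ}, valid for both bosons and fermions.

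\begin{proposition}[\cite{OZ}]\label{prop:OZ}
Let $N\geq2$ and $2N<\dim F<\infty$. Let $B$ be a self-adjoint operator on $\cK_F$ that is not of the form $\dG(b)$ with $b\in\mathcal B(F)$. Then $\Gamma(\cU(F))$ and $\{\e^{-\ii tB}\}_{t\in\R}$ generate a dense subgroup of $\cU(\cK_F)$.
\end{proposition}

\begin{theorem}\label{thm:many}
Let $N\geq2$, and assume Hypotheses~\ref{hyp:trap} and~\ref{hyp:anharmonic}. If $w$ is not almost everywhere constant, then the propagators of \eqref{eq:many} are strongly dense in $\cU(\hilb)$.
\end{theorem}

\begin{proof}
\emph{Step 1: compression.} Let $F\subset C_c^\infty(\R^d)$ be finite-dimensional, with projection $P_F$, and let $Q$ be the projection onto $\cK_F$. The operator $\dG(1-P_F)$ has kernel $\cK_F$ and spectrum in $\{0,\dots,N\}$. Put
\[
 R:=\exp\Bigl(\frac{2\pi\ii}{N+1}\,\dG(1-P_F)\Bigr).
\]
By Lemma~\ref{lem:onebody}, $R^{\pm1}\in\cG$. These operators preserve $\cC$ and fix $\cK_F$ pointwise. For $\Phi\in\cK_F$ we get
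\[
 \frac1{N+1}\sum_{m=0}^NR^{-m}HR^m\Phi=QH\Phi=:H_F\Phi .
\]
Corollary~\ref{cor:rules}(ii) gives $\e^{-\ii tH_F}\in\cG_{\cK_F}$ for all $t\in\R$. Lemma~\ref{lem:onebody} also gives $\Gamma(\cU(F))\subset\cG_{\cK_F}$.

\emph{Step 2: a two-body matrix element.} Since $w$ is even and nonconstant, it is not affine. Hence there are four distinct points $y,y',z,z'$ with
\[
 \omega:=w(y-z)-w(y'-z)-w(y-z')+w(y'-z')\neq0 ,
\]
such that the four arguments are Lebesgue points of $w$. Let $\chi_v$ be the translate to $v$ of a real, normalized bump function of small support. Set
\[
 \phi_1^\pm=\frac{\chi_y\pm\chi_{y'}}{\sqrt2},\qquad\phi_2^\pm=\frac{\chi_z\pm\chi_{z'}}{\sqrt2},
\]
and let $\phi_3,\dots,\phi_N$ be further normalized bumps. Choose all the bumps with disjoint supports. Let $\Phi^\pm\in\hilb$ be the normalized (anti)symmetrized product of $\phi_1^\pm,\phi_2^\pm,\phi_3,\dots,\phi_N$.

These two states differ in two orbitals, so every one-body operator has zero matrix element between them. The exchange term of the interaction vanishes because the supports are disjoint. Therefore
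\[
 \ip{\Phi^-}{H\Phi^+}=\frac14\iint(\chi_y^2-\chi_{y'}^2)(x)\,w(x-x')\,(\chi_z^2-\chi_{z'}^2)(x')\,\dd x\,\dd x' .
\]
This tends to $\omega/4$ as the bump is concentrated by scaling. Fix a bump for which it is nonzero.

\emph{Step 3: conclusion.} If $F$ contains these $N+2$ orbitals, then $H_F$ is not of the form $\dG(b)$. If also $\dim F>2N$, Step~1 and Proposition~\ref{prop:OZ} give $\cG_{\cK_F}=\cU(\cK_F)$. Let $F$ increase to a dense subspace of $\sps$. Any two finite orthonormal families of equal length in $\hilb$ can be approximated by orthonormal families in one $\cK_F$, and a unitary of $\cK_F$ maps one to the other. Hence $\cG=\cU(\hilb)$.
\end{proof}

\begin{corollary}\label{cor:radial}
Let $N\geq2$ and $d\geq2$. Assume Hypothesis~\ref{hyp:trap}, with $V$ radial. Then \eqref{eq:many} is approximately controllable if and only if $V$ is not quadratic and $w$ is not constant.
\end{corollary}

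\begin{proof}
If $V$ is quadratic, the propagators factorize into a centre-of-mass part and a relative part \cite{Kohn,Dobson}, so they preserve product vectors. If $w$ is constant, they preserve the Slater determinants in the fermionic case and the vectors $\phi^{\otimes N}$ in the bosonic case. In each case a closed proper subset of the unit sphere is invariant.

Conversely, we show that a radial $V$ violating Hypothesis~\ref{hyp:anharmonic} is quadratic. If the Hessian has a period $\lambda\neq0$, then every vector of length $|\lambda|$ is a period. These vectors generate $\R^d$, so the Hessian is constant.

If $V-q$ is separable, then $\partial_\eta\partial_\nu V$ is constant for one orthonormal pair $\eta,\nu$, and hence for all such pairs. Thus all mixed third derivatives of $V$ vanish. The pair $(e_j\pm e_k)/\sqrt2$, with $j\neq k$, then gives $\partial_j^3V=\partial_j\partial_k^2V=0$. So $V$ is quadratic, and Theorem~\ref{thm:many} completes the proof.
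\end{proof}

\subsection{Bound states of Coulomb systems}\label{sec:coulomb}

We now drop Hypothesis~\ref{hyp:trap}. Let $N=1$, $d=3$ and
\begin{equation}\label{eq:coulomb}
 V(x)=-\sum_{k=1}^M\frac{Z_k}{|x-R_k|},\qquad Z_k>0 .
\end{equation}
The operators $H+u\cdot x$ are again essentially self-adjoint on $\cC$ \cite[Thm.~X.38 and its corollary]{RS}, and we define $\cG$ as before. We can no longer use $H\in\fg$, but the proof of Lemma~\ref{lem:kicks} did not need it. That lemma and Lemma~\ref{lem:closure}(i) give
\begin{equation}\label{eq:KH}
 -\Delta+V*\mu\in\fg_+\quad\text{for every probability measure }\mu .
\end{equation}
Indeed, for finitely supported $\mu$ this operator is a convex combination of translates of $H$. The general case follows by weak approximation of $\mu$, since $a\mapsto V_a\Phi$ is bounded and continuous in $L^2$ for $\Phi\in\cC$.

Fix a centred Gaussian probability density $\mu_0$, and put $H_0=-\Delta+V*\mu_0$. Let $\cK$ be the closed span of the eigenvectors of $H_0$, with projection $P$. The potential $V*\mu_0$ is smooth and bounded. At infinity it behaves like a negative multiple of $|x|^{-1}$, and its gradient is $O(|x|^{-2})$. Hence $H_0$ has essential spectrum $[0,\infty)$, no positive eigenvalues, and a strictly positive ground state \cite[Thms.~XIII.6, XIII.46, XIII.58]{RS}. The ground state is positive at every point by Harnack's inequality. In particular,
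\begin{equation}\label{eq:P}
 \mathbf 1_{(-\infty,0)}(H_0)\leq P\leq\mathbf 1_{(-\infty,0]}(H_0).
\end{equation}
Let $\fb_\cK\subset\mathcal B(\cK)$ be the Lie algebra associated with $\cG_\cK$ by Definition~\ref{def:g}.

\begin{lemma}\label{lem:toeplitz}
If $f$ is continuous and vanishes at infinity, then $PfP\in\fb_\cK$.
\end{lemma}

\begin{proof}
First let $f=V*\Delta\sigma=4\pi\sum_kZ_k\,\sigma(\cdot-R_k)$, with real $\sigma\in C_c^\infty$. For small $|s|$, the function $\mu_0+s\Delta\sigma$ is a probability density, so $H_0+sf\in\fg_+$ by \eqref{eq:KH}.

Let $\mathsf F\subset\R$ be finite and symmetric, let $\theta\in\R$, and put $q(t)=\theta\sum_{\omega\in\mathsf F}\e^{-\ii\omega t}$, which is real. For small $\varepsilon>0$, the propagator of $H_0+\varepsilon q(t)f$ belongs to $\cG$, as one sees by approximating $q$ with step functions. At time $1/\varepsilon$ it equals $\e^{-\ii H_0/\varepsilon}U_\varepsilon(1)$, where $U_\varepsilon$ is generated by the uniformly bounded family
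\[
 B_\varepsilon(r)=q(r/\varepsilon)\,\e^{\ii rH_0/\varepsilon}f\,\e^{-\ii rH_0/\varepsilon},\qquad r\in[0,1].
\]
Write $P_\lambda$ for the projection onto $\ker(H_0-\lambda)$. The operator
\[
 B_{\mathsf F}:=\sum_{\omega\in\mathsf F}\sum_\lambda P_{\lambda+\omega}fP_\lambda
\]
is bounded and self-adjoint on $\cK$. If $H_0\Phi=\lambda\Phi$, then $B_\varepsilon(r)\Phi=\theta\sum_{\omega\in\mathsf F}\e^{\ii r(H_0-\lambda-\omega)/\varepsilon}f\Phi$. By the mean ergodic theorem, the relative action
\[
 \chi(r)=\int_0^r\bigl(B_\varepsilon(r')-\theta B_{\mathsf F}\bigr)\Phi\,\dd r'
\]
tends to zero uniformly on $[0,1]$ as $\varepsilon\to0$. Theorem~\ref{thm:averaging}, with the span of the eigenvectors as core, gives $U_\varepsilon(1)\to\e^{-\ii\theta B_{\mathsf F}}$ on $\cK$. By Lemma~\ref{lem:closure}(ii), we may let $\varepsilon\to0$ along a sequence for which $\e^{-\ii H_0/\varepsilon}\to1$ on $\cK$. Thus $\e^{-\ii\theta B_{\mathsf F}}\in\cG_\cK$ for all $\theta$.

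Now let $\mathsf F$ increase to the countable set of all differences of eigenvalues. Then $B_{\mathsf F}\Phi\to Pf\Phi$ for every eigenvector $\Phi$, so $PfP\in\fb_\cK$ by Lemma~\ref{lem:closure}(i).

It remains to see that the functions $f$ used above span a dense subspace of $C_0(\R^3)$. A finite measure $m$ that annihilates them satisfies $\hat m(\xi)\sum_kZ_k\e^{\ii\xi\cdot R_k}=0$. The second factor is real-analytic and nonzero at the origin. Since $\hat m$ is continuous, $m=0$.
\end{proof}

\begin{proposition}\label{prop:rankone}
We have $\cG_\cK=\cU(\cK)$.
\end{proposition}

\begin{proof}
By \eqref{eq:P}, $H_0$ is bounded on $\cK$. So $\cK$ embeds continuously in $H^2(\R^3)$, and hence in the bounded H\"older continuous functions. There is therefore a continuous map $x\mapsto v_x\in\cK$ such that $\psi(x)=\ip{v_x}{\psi}$ for $\psi\in\cK$. The vectors $v_x$ span a dense subspace of $\cK$. None of them is zero, because the ground state has no zeros. Letting $f$ concentrate at $x$ in Lemma~\ref{lem:toeplitz} gives $\kb{v_x}{v_x}\in\fb_\cK$.

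Call a nonzero finite-dimensional subspace $F\subset\cK$ \emph{full} if $\mathcal B(F)\subset\fb_\cK$, operators being extended by zero. Each line $\mathbb Cv_x$ is full. We claim that if $F$ is full and $v_x$ is not orthogonal to $F$, then $F+\mathbb Cv_x$ is full.

Write $v_x=v+v'$ with $0\neq v\in F$ and $v'\perp F$, and put $T=\kb{v_x}{v_x}$. Then
\[
 [P_F,T]+[P_F,[P_F,T]]=2\kb{v}{v'} .
\]
Commutators with $\mathcal B(F)$, followed by adjoints, give all $\kb{\phi}{v'}$ and $\kb{v'}{\phi}$ with $\phi\in F$. Subtracting such terms and $\kb{v}{v}$ from $T$ gives $\kb{v'}{v'}$. This proves the claim.

By continuity, any finite set of points of $\R^3$ lies on a finite chain $x_1,x_2,\dots$ with $\ip{v_{x_j}}{v_{x_{j+1}}}\neq0$. So there is an increasing sequence of full subspaces with dense union. Lemma~\ref{lem:closure}(iii) concludes the proof.
\end{proof}

\begin{theorem}\label{thm:coulomb}
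Let $V$ be given by \eqref{eq:coulomb}, and let $\hilb_{\rm b}$ be the closed span of the eigenfunctions of $-\Delta+V$ with negative eigenvalues. Let $(\phi_j)_{j\leq n}$ and $(\psi_j)_{j\leq n}$ be orthonormal families in $\hilb_{\rm b}$, and let $\varepsilon>0$. Then there is a propagator $U$ of \eqref{eq:main} such that $\|U\phi_j-\psi_j\|<\varepsilon$ for all $j$.
\end{theorem}

\begin{proof}
Let the variance of $\mu_0$ tend to zero. Then $H_0\to H$ on $\cC$, and hence in the strong resolvent sense. Let $H\phi=\lambda\phi$ with $\lambda<0$, and choose a continuous function $g$ with $0\leq g\leq\mathbf 1_{(-\infty,0)}$ and $g(\lambda)=1$. Then $g(H_0)\phi\to\phi$, so $P\phi\to\phi$ by \eqref{eq:P}. By density, this holds for all $\phi\in\hilb_{\rm b}$.

For small variance, both families are therefore within $\varepsilon/3$ of orthonormal families in $\cK$. Proposition~\ref{prop:rankone} provides a propagator that maps the first of these to within $\varepsilon/3$ of the second.
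\end{proof}

\section{Discussion}\label{sec:discussion}

Theorem~\ref{thm:one} shows that resonances and degeneracies of the spectrum are not obstructions to control by a uniform field. The only obstructions are the two visible ones: harmonic traps preserve Gaussian states, and separable traps preserve product states. The reason is that the proof works in position space. Once translations are available as generators, the limit \eqref{eq:key} turns the vector space $\cM$ into an algebra of functions, which can be classified by its periods.

The results give no estimate of the control time. Recurrence is used to reverse the free evolution, and the times involved may be very long. In view of \cite{BCT}, they cannot in general be made small. For weak fields in Theorem~\ref{thm:one}, the strong kicks of Lemma~\ref{lem:kicks} are themselves synthesized by recurrence.

Some hypotheses may be removable. The growth condition for $d\geq2$ enters only in Lemma~\ref{lem:frequency}, and we do not know whether it is needed. Local square integrability excludes hard walls and the potential $|x|^{-1}$ in the plane. For interacting particles in non-radial traps, Hypothesis~\ref{hyp:anharmonic} is only shown to be sufficient. We have also used all $d$ components of the field. With a fixed polarization, symmetries of $V$ create further obstructions.

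Finally, Theorem~\ref{thm:coulomb} uses fields of unbounded amplitude, and it says nothing about states in the continuous spectrum. It is restricted to one electron, because the density at a point, compressed to the bound states, is then of rank one. The corresponding statement for many-electron atoms is not settled here.

\end{document}
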